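\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[Meromorphic solutions of difference equations]{Meromorphic solutions of higher order difference equations and parabolic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Shimomura and Yanagihara, every equation $y(z+1)=R(y(z))$ with a non-constant rational function $R$ has a non-constant meromorphic solution in $\CC$. We show that this fails in every order $n\ge 2$: there are explicit autonomous rational equations with no meromorphic solution at all. On the other hand, we prove an existence theorem in every order, with no assumptions on the multipliers of fixed points. It covers every non-birational second order equation whose right hand side has no indeterminacy point on the diagonal. The same method applies to every endomorphism of $\PP^n$ of degree at least $2$.

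The main local step is a construction of solutions at an arbitrary isolated fixed point with multiplier $1$. It also shows that in any dimension, a holomorphic germ tangent to the identity with an isolated fixed point has a {\bf parabolic curve}.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper we study the existence of meromorphic solutions of a {\bf rational difference equation}
\begin{equation}\label{eq}
y(z+n)=R(y(z),\dots,y(z+n-1)),\qquad R\in\CC(y_0,\dots,y_{n-1}).
\end{equation}
Write $R=N/D$ with coprime polynomials $N,D$. By a {\bf solution} we mean a meromorphic function $y$ on all of $\CC$ for which $D(y(z),\dots,y(z+n-1))\not\equiv0$ and \eqref{eq} holds. Solutions of systems are defined in the same way.

For $n=1$ the situation is well understood. Following work of Poincar\'e \cite{P} and Kimura \cite{K}, Shimomura \cite{S} and Yanagihara \cite{Y1} showed that a non-constant solution exists whenever $R$ is non-constant. Later Yanagihara \cite{Y2} obtained existence results for higher order equations which are linear in $y(z+1),\dots,y(z+n)$. Because of this abundance of solutions, Ablowitz, Halburd and Herbst \cite{AHH} based their discrete Painlev\'e property on the growth of meromorphic solutions rather than on their existence; see also the survey \cite{HK}. These results leave open whether every equation \eqref{eq} has a meromorphic solution.

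We show that the answer is negative (Theorem \ref{nosol} and Corollary \ref{none}). For instance, the equation
\begin{equation}\label{counter}
y(z+2)=-\frac{y(z+1)^{14}\,\bigl(1+y(z)^{13}\bigr)}{y(z)^{13}\,\bigl(1+y(z+1)^{13}\bigr)}
\end{equation}
has no solutions. We also show what goes wrong in such examples. Namely, a second order equation with $\deg_{y_0}R\ge2$ always has a non-constant solution, unless $R$ has an indeterminacy point on the diagonal of $\PP^1\times\PP^1$. This is a special case of Theorem \ref{main}, which holds in every order and whose hypotheses can be read off directly from $N$ and $D$.

The main obstacle to such a theorem is local. In dimension $1$, a fixed point with multiplier $1$ gives a solution by the Leau--Fatou flower theorem. The higher dimensional analogs of petals are parabolic curves. For germs tangent to the identity they were constructed by \'Ecalle \cite{E} and Hakim \cite{Hak} along non-degenerate characteristic directions, and by Abate \cite{A} at all isolated fixed points in dimension $2$. Abate and Tovena \cite{AT} showed that the approach through blow-ups breaks down in dimension $3$, and to our knowledge existence in dimension $\ge3$ has remained open. We prove it in Theorem \ref{parab}. The proof uses neither normal forms nor blow-ups: we make the fixed point repelling, and take a limit of suitably normalized Poincar\'e functions.

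Section 2 collects the classical facts that we need. Section 3 contains the local construction and the theorem on parabolic curves. In Section 4 we combine this construction with residue formulas to obtain global solutions. Section 5 is devoted to examples. There we treat \eqref{counter}, and show that the existence problem for rational systems contains the existence problem for entire curves in algebraic varieties.

\section{Preliminaries}

\subsection{Multipliers}
Let $F$ be a holomorphic map defined near a fixed point $p\in\CC^n$; we do not assume that $F$ is invertible. The eigenvalues $\lambda_1,\dots,\lambda_n$ of $dF_p$ are called the {\bf multipliers} of $p$. We set $\chi_p(t):=\det(t-dF_p)$.

\begin{definition}
The point $p$ is {\bf weakly unstable} if it has a multiplier $\lambda$ with $|\lambda|>1$ or $\lambda=1$.
\end{definition}

\begin{lemma}\label{half}
If $p$ is not weakly unstable, then $\chi_p(1)\ne0$ and
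$$
\re\frac{\chi_p'(1)}{\chi_p(1)}\ge\frac n2.
$$
\end{lemma}

\begin{proof}
We have $\chi_p'(1)/\chi_p(1)=\sum_i(1-\lambda_i)^{-1}$, and
$$
\re\frac1{1-\lambda}-\frac12=\frac{1-|\lambda|^2}{2|1-\lambda|^2}.\qedhere
$$
\end{proof}

\subsection{Poincar\'e functions}
The next lemma goes back to \cite{P}. We include its short proof.

\begin{lemma}\label{poinc}
Let $\lambda$ be a multiplier of $p$ of maximal modulus, and suppose that $|\lambda|>1$. Then there is a non-constant holomorphic germ $\varphi:(\CC,0)\to(\CC^n,p)$ such that $\varphi(\lambda u)=F(\varphi(u))$.
\end{lemma}

\begin{proof}
We may assume that $p=0$. Let $v$ be an eigenvector for $\lambda$, and fix $K$ with $|\lambda|<K<|\lambda|^2$. For a suitable norm on $\CC^n$, the map $F$ is $K$-Lipschitz on a ball of some radius $\delta$ about $0$. Also, $|F(uv/\lambda)-uv|\le C|u|^2$ for small $u$ and some $C>0$. Let $M:=C/(1-K|\lambda|^{-2})$, and let $r>0$ be so small that this estimate holds for $|u|<r$ and $r|v|+Mr^2<\delta$.

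Consider the holomorphic maps $\varphi$ on the disk $|u|<r$ with $|\varphi(u)-uv|\le M|u|^2$. They form a complete metric space with distance $\sup|\varphi_1(u)-\varphi_2(u)|/|u|^2$. The operator $\varphi(u)\mapsto F(\varphi(u/\lambda))$ preserves this space and contracts distances by the factor $K|\lambda|^{-2}<1$. Its fixed point is the required germ.
\end{proof}

\subsection{The Lefschetz formula}
We will use the following case of the Atiyah--Bott fixed point formula \cite{AB}. Let $F:\PP^n\to\PP^n$ be a holomorphic map given by homogeneous polynomials of degree $d$, and suppose that no fixed point of $F$ has multiplier $1$. Then for $0\le k\le n$
\begin{equation}\label{lef}
\sum_{F(p)=p}\frac{\operatorname{tr}\Lambda^k dF_p}{\det(1-dF_p)}
=\sum_q(-1)^q\operatorname{tr}\bigl(F^*|_{H^q(\PP^n,\Omega^k)}\bigr)=(-d)^k.
\end{equation}

\subsection{Value distribution}
We use the standard notation $m,N,\overline N,T$ of Nevanlinna theory (\cite{Hay}, Chapters 1, 2), always with $r\ge1$. Besides the first main theorem and the elementary inequalities for $T$, we need two consequences of the second main theorem. Let $f$ be a non-constant meromorphic function on $\CC$. First,
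\begin{equation}\label{smt}
(1-o(1))\,T(r,f)\le\overline N(r,f)+\overline N(r,1/f)+\overline N(r,1/(f-1))
\end{equation}
as $r\to\infty$ outside a set of finite measure. Second, there are at most four values $a$ such that all solutions of $f(z)=a$ are multiple.

\section{Solutions near a fixed point}

\subsection{The local existence theorem}
By a {\bf left half-plane} we mean a set $\Pi=\{z:\re(\alpha z)<c\}$, where $\re\alpha>0$ and $c\in\mathbb R$. Thus $\Pi\subset\Pi+1$, and the sets $\Pi+k$, $k\ge0$, exhaust $\CC$.

\begin{theorem}\label{local}
Let $p$ be an isolated weakly unstable fixed point of a holomorphic map $F$ defined near $p\in\CC^n$. Then there are a left half-plane $\Pi$ and a bounded non-constant holomorphic map $Y$ from $\Pi$ to the domain of $F$ such that for all $z\in\Pi$
$$
Y(z)=F(Y(z-1)),\qquad \lim_{k\to\infty}Y(z-k)=p.
$$
If all multipliers of $p$ have modulus $\le1$, then one can take $\Pi=\{\re z<0\}$, and $Y(z)\to p$ uniformly as $\re z\to-\infty$.
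\end{theorem}

\begin{proof}
If some multiplier has modulus $>1$, take $Y(z):=\varphi(e^{z\log\lambda})$, with $\lambda$ and $\varphi$ as in Lemma \ref{poinc}. So we may assume that $p=0$, that $1$ is a multiplier, and that all multipliers have modulus $\le1$.

Choose $\rho>0$ such that $F$ is holomorphic near the closure of the Euclidean ball $B=\{|x|<\rho\}$ and has no fixed point in $\overline B$ other than $0$. Choose $K$ such that $|F(x)|\le K|x|$ on $\overline B$.

For $0<\varepsilon<1$ let $F_\varepsilon:=e^\varepsilon F$. Then $e^\varepsilon$ is a multiplier of maximal modulus for $F_\varepsilon$ at $0$. So Lemma \ref{poinc} gives a non-constant germ $\varphi_\varepsilon$ with $\varphi_\varepsilon(0)=0$ and
\begin{equation}\label{fe}
\varphi_\varepsilon(u)=F_\varepsilon(\varphi_\varepsilon(e^{-\varepsilon}u)).
\end{equation}
Let $r_\varepsilon$ be the supremum of all $r$ such that $\varphi_\varepsilon$ extends to a holomorphic map from the disk $|u|<r$ to $B$. By Liouville's theorem, $r_\varepsilon<\infty$. Formula \eqref{fe} extends $\varphi_\varepsilon$ holomorphically to the larger disk $|u|<e^\varepsilon r_\varepsilon$. Hence, by maximality of $r_\varepsilon$, there is a point $u_\varepsilon$ with $|u_\varepsilon|=r_\varepsilon$ and $|\varphi_\varepsilon(u_\varepsilon)|=\rho$. Set
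$$
Y_\varepsilon(z):=\varphi_\varepsilon(u_\varepsilon e^{\varepsilon z}),\qquad \re z\le0.
$$
This map takes values in $\overline B$ and satisfies $Y_\varepsilon(z)=e^\varepsilon F(Y_\varepsilon(z-1))$. Since $|Y_\varepsilon(0)|=\rho$, we obtain
\begin{equation}\label{lower}
|Y_\varepsilon(-1)|\ge\frac{\rho}{eK}.
\end{equation}

By Montel's theorem, along some sequence $\varepsilon\to0$ the maps $Y_\varepsilon$ converge locally uniformly on $\Pi=\{\re z<0\}$ to a holomorphic map $Y:\Pi\to\overline B$. We have $Y(z)=F(Y(z-1))$, and $Y(-1)\ne0$ by \eqref{lower}. If $Y$ were constant, its value would be a nonzero fixed point of $F$ in $\overline B$. So $Y$ is non-constant.

Finally, Cauchy's inequality gives $|Y'(z)|\le\rho/|\re z|$. Therefore
$$
F(Y(z))-Y(z)=Y(z+1)-Y(z)\to0
$$
uniformly as $\re z\to-\infty$. Thus every limit value of $Y(z)$ as $\re z\to-\infty$ is a fixed point of $F$ in the compact set $\overline B$, and so equals $0$.
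\end{proof}

\begin{remark}
Producing invariant sets of a neutral fixed point as limits of invariant sets of nearby maps is a familiar idea; it underlies P\'erez-Marco's construction of hedgehogs \cite{PM}. The point above is that the perturbed multiplier is real. Because of this, all the maps $Y_\varepsilon$ are defined on the same half-plane, and the parametrization survives in the limit.
\end{remark}

\subsection{Parabolic curves}
Let $F:(\CC^n,0)\to(\CC^n,0)$ be a holomorphic germ {\bf tangent to the identity}, i.e., $dF_0=1$.

\begin{definition}[\cite{A}]
A {\bf parabolic curve} for $F$ is an injective holomorphic map $\gamma:\Delta\to\CC^n$, where $\Delta\subset\CC$ is a simply connected domain with $0\in\partial\Delta$, such that

(i) $\gamma$ extends continuously to $0$, with $\gamma(0)=0$;

(ii) $F(\gamma(\Delta))\subset\gamma(\Delta)$, and the iterates $F^k$ converge to $0$ on $\gamma(\Delta)$.
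\end{definition}

\begin{theorem}\label{parab}
Suppose that $0$ is an isolated fixed point of $F$. Then there is an injective holomorphic map $Z:\{\re z>0\}\to\CC^n\setminus\{0\}$ such that $F(Z(z))=Z(z+1)$ and $Z(z)\to0$ uniformly as $\re z\to+\infty$. In particular, $F$ has a parabolic curve.
\end{theorem}

\begin{proof}
Apply Theorem \ref{local} to $F^{-1}$ and put $Z(z):=Y(-z)$. Then $Z$ is bounded and non-constant, satisfies $F(Z(z))=Z(z+1)$, and tends to $0$ as required.

Let us show that $Z$ is injective. Suppose that $Z(a)=Z(b)$ with $a\ne b$. Then the bounded holomorphic map $w\mapsto Z(a+w)-Z(b+w)$ on the half-plane $\re w>0$ vanishes at all positive integers. These points violate the Blaschke condition, since $\sum_k k/(1+k^2)=\infty$. So this map is zero, i.e., $Z$ has period $\omega=b-a$.

If $\re\omega\ne0$, this implies $Z\equiv0$, a contradiction. If $\re\omega=0$, then $Z(z)=\psi(e^{-cz})$, where $c=2\pi/|\omega|$ and $\psi$ is holomorphic in the unit disk with $\psi(0)=0$. Write $\psi(u)=u^mv+O(u^{m+1})$ with $m\ge1$ and $v\ne0$. Comparing leading terms in $F(\psi(u))=\psi(e^{-c}u)$, we get $v=e^{-cm}v$, which is again a contradiction.

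Thus $Z$ is injective. It omits $0$, since $Z(a)=0$ would imply $Z(a+1)=0$. To obtain a parabolic curve, let $\Delta$ be the image of the sector $|\arg(z-1)|<\pi/4$ under $z\mapsto1/z$, and set $\gamma(\zeta):=Z(1/\zeta)$.
\end{proof}

\begin{remark}
We do not claim that this curve has a tangent direction at $0$, or that it is asymptotic to a formal invariant curve. So Theorem \ref{parab} is consistent with the examples in \cite{AT} of germs without robust parabolic curves.
\end{remark}

\section{Global solutions}

\subsection{Scalar equations}
To equation \eqref{eq} we attach the polynomial
$$
\Phi(y_0,\dots,y_n):=y_nD(y_0,\dots,y_{n-1})-N(y_0,\dots,y_{n-1}).
$$
Let $d$ be its total degree and $\Phi_{\rm top}$ its homogeneous part of degree $d$. We call
$$
h(t):=\Phi_{\rm top}(1,t,\dots,t^n)
$$
the {\bf symbol} of the equation.

\begin{theorem}\label{main}
Suppose that

(i) $N$ and $D$ have no common zero of the form $(a,\dots,a)$, $a\in\CC$;

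(ii) $h(1)\ne0$ and $\re\dfrac{h'(1)}{h(1)}<\dfrac{nd}2$.

\noindent Then equation \eqref{eq} has a non-constant meromorphic solution. If $R$ is a polynomial, it has a non-constant entire solution.
\end{theorem}

\begin{proof}
Consider the rational map
$$
F(y_0,\dots,y_{n-1}):=(y_1,\dots,y_{n-1},R(y_0,\dots,y_{n-1}))
$$
and the polynomials
$$
\phi(a):=\Phi(a,\dots,a),\qquad \psi(a):=\sum_{j=0}^n j\,(\partial_j\Phi)(a,\dots,a),
$$
where $\partial_j=\partial/\partial y_j$. Up to terms of lower degree, $\phi(a)$ equals $h(1)a^d$ and $\psi(a)$ equals $h'(1)a^{d-1}$.

Let $a$ be a root of $\phi$ and $p(a):=(a,\dots,a)\in\CC^n$. By (i), $D(p(a))\ne0$, so $F$ is holomorphic near $p(a)$ and fixes it. Every fixed point of $F$ in the set $D\neq0$ is of this form, so these fixed points are isolated. At the point $(a,\dots,a)$ we have $\partial_n\Phi=D$, and $\partial_j\Phi=-D\,\partial_jR$ for $j<n$. Since $dF$ is a companion matrix, it follows that
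$$
D(p(a))\,\chi_{p(a)}(t)=\sum_{j=0}^n(\partial_j\Phi)(a,\dots,a)\,t^j.
$$
At $t=1$ the right hand side has value $\phi'(a)$ and derivative $\psi(a)$.

We claim that one of the points $p(a)$ is weakly unstable. Assume the contrary. Then by Lemma \ref{half} all $d$ roots of $\phi$ are simple, and the residue theorem gives
$$
\frac{h'(1)}{h(1)}=\sum_{\phi(a)=0}\frac{\psi(a)}{\phi'(a)}=\sum_{\phi(a)=0}\frac{\chi_{p(a)}'(1)}{\chi_{p(a)}(1)}.
$$
By Lemma \ref{half}, the real part of the last sum is at least $nd/2$. This contradicts (ii) and proves the claim.

Let $Y=(Y_0,\dots,Y_{n-1}):\Pi\to\CC^n$ be the map provided by Theorem \ref{local} at such a point $p(a)$. Since $Y(z-k)\to p(a)$, the function $D\circ Y$ is not identically zero. Hence the same is true for any meromorphic continuation of $Y$ to a larger half-plane. Thus the formula $Y(z)=F(Y(z-1))$ continues $Y$ meromorphically to $\Pi+1$, $\Pi+2$, and so on, and therefore to $\CC$. If $R$ is a polynomial, no poles appear.

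Now $Y_j(z)=Y_0(z+j)$, so $y:=Y_0$ solves \eqref{eq}. It is non-constant because $Y$ is.
\end{proof}

\begin{remark}
For $n=1$ the claim in this proof is the theorem of Fatou and Julia on weakly repelling fixed points, and our argument is modeled on its proof by the holomorphic index formula (see \cite{M}, Section 12).
\end{remark}

Let us give a version of Theorem \ref{main} that is invariant under M\"obius transformations of $y$. Put $d_j:=\deg_{y_j}R=\max(\deg_{y_j}N,\deg_{y_j}D)$. We say that $R$ is {\bf regular on the diagonal} if the rational map $R:(\PP^1)^n\dashrightarrow\PP^1$ has no indeterminacy point of the form $(a,\dots,a)$, $a\in\PP^1$.

\begin{corollary}\label{multi}
If $R$ is regular on the diagonal and
\begin{equation}\label{degcond}
\sum_{j=0}^{n-1}(n-2j)\,d_j>n,
\end{equation}
then equation \eqref{eq} has a non-constant meromorphic solution. For $n=1$ and $n=2$, condition \eqref{degcond} just says that $d_0\ge2$.
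\end{corollary}

\begin{proof}
If $R(a,\dots,a)=a$ for all $a$, then $y=e^{2\pi iz}$ is a solution. Otherwise, after a M\"obius transformation of $y$, we may assume that $R(\infty,\dots,\infty)\ne\infty$. Together with regularity at this point, this means that the monomial $\prod_jy_j^{d_j}$ occurs in $D$. Hence $\Phi_{\rm top}$ is a nonzero multiple of $y_n\prod_jy_j^{d_j}$, and
$$
d=1+\sum_jd_j,\qquad \frac{h'(1)}{h(1)}=n+\sum_jjd_j.
$$
So condition (ii) of Theorem \ref{main} is equivalent to \eqref{degcond}, while (i) follows from regularity. The resulting solution is non-constant and does not stay in the indeterminacy locus of $R$. Therefore it remains a solution when the M\"obius transformation is undone.
\end{proof}

\subsection{Endomorphisms of projective space}

\begin{theorem}\label{proj}
Let $F:\PP^n\to\PP^n$ be a holomorphic map given by homogeneous polynomials of degree $d\ge2$. Then there is a non-constant holomorphic map $Y:\CC\to\PP^n$ such that $Y(z+1)=F(Y(z))$.
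\end{theorem}

\begin{proof}
The fixed points of $F$ are isolated. Indeed, on a curve of fixed points the line bundles $\mathcal O(1)$ and $F^*\mathcal O(1)=\mathcal O(d)$ would have the same degree.

Suppose that no fixed point is weakly unstable. Then \eqref{lef} gives
$$
\sum_p\frac{\chi_p(t)}{\chi_p(1)}=\sum_{k=0}^nd^kt^{n-k}.
$$
Setting $t=1$, we see that there are $\sum_kd^k$ fixed points. Differentiating at $t=1$ and using Lemma \ref{half}, we get $\sum_k(\frac n2-k)d^k\ge0$. But this sum is negative, as one sees by pairing the terms with indices $k$ and $n-k$.

So there is a weakly unstable fixed point. It remains to apply Theorem \ref{local} in a chart and to continue $Y$ to $\CC$ by the equation.
\end{proof}

\section{Examples}

\subsection{Equations with solutions}

\begin{example}
Let $P,Q$ be coprime polynomials in one variable with $\deg P\ge\deg Q+2$, and let $S$ be a polynomial of degree less than $\deg P-\deg Q$. For the equation
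$$
y(z+n)+S(y(z+1),\dots,y(z+n-1))=\frac{P(y(z))}{Q(y(z))},
$$
condition (i) holds and the symbol is a nonzero constant, so Theorem \ref{main} applies. For linear $S$ these are the equations considered in \cite{Y2}.
\end{example}

\begin{example}
Let $R=c\prod_jy_j^{m_j}+S$, where $c\ne0$, $d=\sum_jm_j\ge2$, and $S$ is any polynomial of degree less than $d$. Then $h'(1)/h(1)=\sum_jjm_j$. So \eqref{eq} has a non-constant entire solution whenever $\sum_j(n-2j)m_j>0$. For $n=2$ this only requires $m_0>0$.
\end{example}

\subsection{Equations without solutions}
We now show that regularity on the diagonal cannot be dropped from Corollary \ref{multi}.

\begin{theorem}\label{nosol}
Let $b\ge13$ be an integer, and let $|\lambda|=1$, $\lambda^b\ne1$. Then the only meromorphic solution of the equation
\begin{equation}\label{bad}
y(z+2)=\lambda\,y(z+1)\,\frac{y(z+1)^b+1}{y(z)^b+1}
\end{equation}
is $y\equiv0$.
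\end{theorem}

The proof has two steps. We first replace a solution by a limit of its translates to the left, whose growth is under control. Then we apply the second main theorem, as one does for functional equations of Fermat type. The first step is the following lemma.

\begin{lemma}\label{limit}
Let $b\ge2$ and $|\lambda|=1$. Let $\xi\not\equiv0$ and $y$ be meromorphic functions on $\CC$ such that
$$
\xi(z+1)=\lambda\xi(z),\qquad y(z+1)=\xi(z)(y(z)^b+1).
$$
Then there are a number $\mu$ with $|\mu|=1$ and a meromorphic function $Y$ on $\CC$ such that $Y(z+1)=\mu\xi(z)(Y(z)^b+1)$ and, for every $j\in\ZZ$,
\begin{equation}\label{growth}
T(r,Y(z+j))\le\frac{T(r,\xi)}{b-1}+O(1).
\end{equation}
\end{lemma}

\begin{proof}
Note that $|\xi|$ and the divisor of $\xi$ are invariant under $z\mapsto z+1$. Let $E$ be an entire function with the same zeros as $\xi$, counted with multiplicity.

We first bound the poles of the translates $y(z-k)$. Fix $z_0\in\CC$. Let $e\ge0$ be the order of vanishing of $E$ at $z_0$, and let $m_k\ge0$ be the order of the pole of $y$ at $z_0-k$. If $m_{k+1}>0$, the equation gives $m_k\ge bm_{k+1}-e$. Thus in all cases $m_{k+1}\le(m_k+e)/b$, so
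$$
m_k\le b^{-k}m_0+\frac e{b-1}.
$$
Since $m_k$ is an integer, $m_k\le e$ as soon as $b^k>m_0$. A closed disk contains only finitely many poles of $y$. Hence on any given closed disk, $E(z)y(z-k)$ is holomorphic for all large $k$.

Next, let $z$ be neither a zero nor a pole of $\xi$, and not a pole of $y$. By the above estimate, all the values $y(z-k)$, $k\ge0$, are finite. Put
$$
\rho(z):=\max\bigl(2,\ (4/|\xi(z)|)^{1/(b-1)}\bigr).
$$
If $|w|\ge\rho(z)$, then $|\xi(z)(w^b+1)|\ge\frac12|\xi(z)||w|^b\ge2|w|$. By induction on $k$, this gives
\begin{equation}\label{pointwise}
|y(z-k)|\le\max\bigl(\rho(z),\ 2^{-k}|y(z)|\bigr).
\end{equation}
Apply \eqref{pointwise} on large circles that avoid the excluded points. By the maximum principle, on every disk the functions $E(z)y(z-k)$ are uniformly bounded for large $k$.

So along some subsequence they converge locally uniformly to an entire function, which we write as $EY$, and $\lambda^{-k}$ converges to some $\mu$. Passing to the limit, we obtain the equation for $Y$ and the bound $|Y|\le\rho$ outside a discrete set. Since $\rho$ is periodic,
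$$
|Y(z+j)|^{b-1}\le C\max(1,\,1/|\xi(z)|)
$$
for a constant $C$. Therefore
$$
(b-1)\,m(r,Y(z+j))\le m(r,1/\xi)+O(1),\qquad (b-1)\,N(r,Y(z+j))\le N(r,1/\xi).
$$
Adding these inequalities, we get \eqref{growth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nosol}]
Suppose that $y\not\equiv0$ is a solution, and set
$$
\xi(z):=\frac{y(z+1)}{y(z)^b+1}.
$$
Then $\xi\not\equiv0$, and \eqref{bad} says that $\xi(z+1)=\lambda\xi(z)$. As $\lambda\ne1$, the function $\xi$ is non-constant, so
$$
\tau(r):=\frac{T(r,\xi)}{b-1}\to\infty.
$$
Let $Y$ be given by Lemma \ref{limit}, and put $Y_j(z):=Y(z+j)$. Thus
\begin{equation}\label{Yj}
Y_{j+1}=\mu\lambda^j\xi\,(Y_j^b+1),\qquad T(r,Y_j)\le\tau+O(1).
\end{equation}
In particular, $Y_j\not\equiv0$ and $Y_j^b+1\not\equiv0$. Solving the equation with $j=1$ for $\xi$, we get $(b-1)\tau\le T(r,Y_2)+bT(r,Y_1)+O(1)$. Hence
\begin{equation}\label{big}
bT(r,Y_1)\ge(b-2)\tau-O(1).
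\end{equation}

Dividing the equations \eqref{Yj} for $j=1$ and $j=0$, we obtain two expressions for the same function:
$$
g:=\frac{Y_2}{\lambda Y_1}=\frac{Y_1^b+1}{Y_0^b+1}.
$$
The first one shows that $T(r,g)\le2\tau+O(1)$. If $g\equiv1$, then $Y(z+1)=\lambda Y(z)$ and $Y_1^b=Y_0^b$, so $\lambda^b=1$, contrary to our assumption. Thus $g\not\equiv1$. Since $Y_1^b-gY_0^b=g-1$, the function
$$
f:=\frac{Y_1^b}{g-1}\qquad\text{satisfies}\qquad f-1=\frac{gY_0^b}{g-1}.
$$
By \eqref{big},
$$
T(r,f)\ge bT(r,Y_1)-T(r,g)-O(1)\ge(b-4)\tau-O(1)\ge9\tau-O(1).
$$
In particular, $f$ is non-constant.

On the other hand, $f$ can take the values $0,1,\infty$ only at zeros and poles of $Y_0,Y_1,Y_2$ and at zeros of $g-1$. So the right hand side of \eqref{smt} is at most $6\tau+2\tau+O(1)$. Since $\tau\to\infty$, this contradicts \eqref{smt}.
\end{proof}

\begin{corollary}\label{none}
Equation \eqref{counter} has no meromorphic solutions. For every $n\ge2$ there is an equation \eqref{eq}, with $R$ depending on $y_0$, that has no meromorphic solutions.
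\end{corollary}

\begin{proof}
A solution $y$ of \eqref{counter} is not identically zero, because of the denominator. Then $1/y$ is a nonzero solution of \eqref{bad} with $b=13$ and $\lambda=-1$, which is impossible. For $n\ge3$, take the equation expressing that $y(z+n-2)+y(z)$ satisfies \eqref{counter}.
\end{proof}

\subsection{Systems and entire curves}
Our conditions for existence are sufficient but not necessary, and we do not give a criterion that applies to every equation. The results of this subsection show that for systems such a criterion would have to be quite deep.

\begin{lemma}\label{guard}
Let $c$ be a meromorphic function on $\CC$ with period $1$ and $c^5\not\equiv1$. If the equation
$$
y(z+1)=y(z)^2+\frac1{c(z)^5-1}
$$
has a meromorphic solution, then $c$ is constant.
\end{lemma}

\begin{proof}
If $c$ is non-constant, it has at most four totally ramified values, so $c^5-1$ has a simple zero $z_0$. Let $m_k\ge0$ be the order of the pole of $y$ at $z_0+k$, $k\in\ZZ$. Since $2m_k\ne1$, the leading terms on the right cannot cancel, so $m_{k+1}=\max(2m_k,1)$. Hence all $m_k$ are positive, and $m_{k+1}=2m_k$. Then the positive integer $m_0$ is divisible by every power of $2$, a contradiction.
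\end{proof}

\begin{proposition}\label{univ}
Let $X\subset\CC^m$ be the zero set of polynomials $Q_1,\dots,Q_s$. There is an explicit autonomous rational system $Y(z+1)=F(Y(z))$ which has a meromorphic solution if and only if there is a meromorphic map $\gamma$ from $\CC$ to $X$ with non-constant first coordinate.
\end{proposition}

\begin{proof}
Let $x,\tilde x$ be two $m$-tuples of variables. Let $\mathcal C$ be the set of polynomials $G(x)+G(\tilde x)$ and $G(x)G(\tilde x)$, where $G$ runs over all $Q_i$ and $x_1Q_i$. Consider the system
$$
x(z+1)=\tilde x(z),\qquad \tilde x(z+1)=x(z),\qquad t(z+1)=t(z)+\frac1{x_1(z)-\tilde x_1(z)},
$$
$$
y_c(z+1)=y_c(z)^2+\frac1{c(x(z),\tilde x(z))^5-1},\qquad c\in\mathcal C.
$$

Suppose that it has a solution. The functions $c(x(z),\tilde x(z))$ have period $1$, so they are constant by Lemma \ref{guard}. Thus each $G(x(z))$ satisfies a monic quadratic equation with constant coefficients, and is therefore constant. The function $x_1$ is non-constant, since $x_1\not\equiv\tilde x_1$. As both $Q_i(x)$ and $x_1Q_i(x)$ are constant, $Q_i(x)\equiv0$. So we can take $\gamma=x$.

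Conversely, given $\gamma$, choose a point $a$ at which $\gamma_1$ is finite and $\gamma_1'(a)\ne0$. Then
$$
x(z)=\gamma(a+e^{\pi iz}),\qquad \tilde x(z)=\gamma(a-e^{\pi iz}),\qquad t=-\frac1{2(x_1-\tilde x_1)},\qquad y_c=\frac{1+\sqrt5}2
$$
is a solution.
\end{proof}

\begin{remark}
Meromorphic maps from $\CC$ to $X$ are the same thing as entire curves in the projective closure of $X$ that are not contained in the hyperplane at infinity. So a general existence criterion for rational systems would determine, in particular, which projective varieties are Brody hyperbolic.
\end{remark}

\begin{thebibliography}{AHH}

\bibitem[A]{A} M. Abate, \emph{The residual index and the dynamics of holomorphic maps tangent to the identity}, Duke Math. J. 107 (2001).

\bibitem[AT]{AT} M. Abate, F. Tovena, \emph{Parabolic curves in $\CC^3$}, Abstr. Appl. Anal. (2003).

\bibitem[AHH]{AHH} M. J. Ablowitz, R. Halburd, B. Herbst, \emph{On the extension of the Painlev\'e property to difference equations}, Nonlinearity 13 (2000).

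\bibitem[AB]{AB} M. F. Atiyah, R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II. Applications}, Ann. of Math. 88 (1968).

\bibitem[E]{E} J. \'Ecalle, \emph{Les fonctions r\'esurgentes, Tome III}, Publ. Math. Orsay, 1985.

\bibitem[Hak]{Hak} M. Hakim, \emph{Analytic transformations of $(\CC^p,0)$ tangent to the identity}, Duke Math. J. 92 (1998).

\bibitem[HK]{HK} R. G. Halburd, R. J. Korhonen, \emph{Meromorphic solutions of difference equations, integrability and the discrete Painlev\'e equations}, J. Phys. A 40 (2007).

\bibitem[Hay]{Hay} W. K. Hayman, \emph{Meromorphic functions}, Clarendon Press, Oxford, 1964.

\bibitem[K]{K} T. Kimura, \emph{On the iteration of analytic functions}, Funkcial. Ekvac. 14 (1971).

\bibitem[M]{M} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem[PM]{PM} R. P\'erez-Marco, \emph{Fixed points and circle maps}, Acta Math. 179 (1997).

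\bibitem[P]{P} H. Poincar\'e, \emph{Sur une classe nouvelle de transcendantes uniformes}, J. Math. Pures Appl. (4) 6 (1890).

\bibitem[S]{S} S. Shimomura, \emph{Entire solutions of a polynomial difference equation}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

\bibitem[Y1]{Y1} N. Yanagihara, \emph{Meromorphic solutions of some difference equations}, Funkcial. Ekvac. 23 (1980).

\bibitem[Y2]{Y2} N. Yanagihara, \emph{Meromorphic solutions of some difference equations of the $n$th order}, Arch. Rational Mech. Anal. 91 (1985).

\end{thebibliography}

\end{document}
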